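\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\av}{Av}
\newcommand{\lap}{\triangle_\mu}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\title[The optimal asymptotic ratio of nearby eigenvalues]{The optimal asymptotic ratio of nearby eigenvalues on weighted Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the eigenvalues of the weighted Laplacian on a closed weighted Riemannian manifold of nonnegative Bakry-\'Emery Ricci curvature satisfy
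\[
\lambda_{k+m}\leq \big(2+C\sqrt{m/k}+C(m/k)^2\big)\lambda_k
\]
for all $k,m\geq1$, with a universal constant $C$. In particular $\lambda_{k+1}\leq(2+O(k^{-1/2}))\lambda_k$, uniformly in the dimension. Spheres show that the constant $2$ is optimal, and real projective spaces show that the rate $k^{-1/2}$ is optimal. The proof rests on a dimension-free weighted $L^4$ estimate for sums of eigenfunctions. We also construct a metric of positive Ricci curvature on $S^3$ with $\lambda_4>4\lambda_2$. Thus the sharp one-dimensional bound for eigenvalue ratios does not extend to manifolds.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Ratios of eigenvalues of the weighted Laplacian}
A \emph{closed weighted Riemannian manifold} $(M,\mu)$ is a closed connected Riemannian manifold $M$ with a probability measure $d\mu=e^{-\psi}d\vol_M$, where $\psi\in C^2(M)$. Its \emph{Bakry-\'Emery Ricci curvature} is $\ric_\mu:=\ric_M+\hess\psi$. Its \emph{weighted Laplacian} $\lap$ is the nonnegative operator on $L^2(\mu)$ associated with the form $\int|\nabla f|^2d\mu$. We write
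\[
0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots
\]
for the eigenvalues of $\lap$, repeated according to multiplicity. This paper is concerned with the following problem.

\begin{prob}\upshape
For $k,m\geq1$, how large is
\[
\Lambda(k,m):=\sup\frac{\lambda_{k+m}(M,\mu)}{\lambda_k(M,\mu)},
\]
where the supremum is over closed weighted Riemannian manifolds of all dimensions with $\ric_\mu\geq0$?
\end{prob}

Funano and Shioya \cite{FS} proved that $\lambda_k/\lambda_1$ is bounded in terms of $k$ alone on such manifolds. Funano \cite[Theorem 1.2]{F13} made the bound quantitative:
\begin{align}\label{funano}
\lambda_k\leq\exp(ck)\lambda_1.
\end{align}
He asked whether \eqref{funano} holds step by step, that is, whether $\Lambda(k,1)$ is bounded independently of $k$ (\cite[Question 6.1]{F13}). Liu \cite{Liu} improved \eqref{funano} to $\lambda_k\leq641k^2\lambda_1$, which has the optimal order in $k$.

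There are related results for special classes of spaces. For Neumann eigenvalues of convex domains in $\R^n$, Funano \cite{F16,F26} obtained $\lambda_{k+1}\leq Cn^4\lambda_k$ and $\lambda_j\leq Cn^{10}(j/k)^2\lambda_k$ for $j\geq k$. For the same domains Tang and Zhang \cite{TZ} proved the sharp bounds $\lambda_2\leq4\lambda_1$ and $\lambda_3\leq9\lambda_1$. Bonifacio and Hinterbichler \cite{BH} proved $\lambda_{k+1}\leq4\lambda_k$ on closed Ricci-flat manifolds with nonnegative Lichnerowicz Laplacian.

The ratio $4$ is attained at the bottom of the spectrum, since $\lambda_3=4\lambda_2$ on a circle. Our main theorem shows that for large indices the right constant is $2$.

\begin{thm}\label{main}
There is a universal constant $C>0$ such that every closed weighted Riemannian manifold with $\ric_\mu\geq0$ satisfies
\[
\lambda_{k+m}\leq\Big(2+C\sqrt{\frac mk}+C\frac{m^2}{k^2}\Big)\lambda_k
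\qquad\text{for all }k,m\geq1.
\]
\end{thm}

The case $k=1$ gives \eqref{funano}, and Liu's inequality up to the value of the constant. Circles show that the quadratic term is needed. The point of the theorem is the range where $m$ is small compared with $k$. There it determines the best constant asymptotically.

\begin{cor}\label{cor}
If $m_k\geq1$ and $m_k/k\to0$, then $\Lambda(k,m_k)\to2$ as $k\to\infty$. Moreover, for each fixed $m\geq1$,
\[
2\sqrt2\leq\limsup_{k\to\infty}\sqrt k\,\big(\Lambda(k,m)-2\big)<\infty.
\]
\end{cor}

The upper bounds follow from Theorem \ref{main}, and the lower bounds come from two examples. On the unit sphere $S^{k-1}$ we have $\lambda_k=k-1$ and $\lambda_{k+1}=2k$, so $\Lambda(k,m)>2$ for every $k\geq2$. On $\R P^n$, with $k=n(n+3)/2$, we have $\lambda_k=2(n+1)$ and $\lambda_{k+1}=4(n+3)$. Hence
\begin{align}\label{rp}
\frac{\lambda_{k+1}}{\lambda_k}=2+\frac4{n+1}\geq2+\frac{2\sqrt2}{\sqrt k}.
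\end{align}

We derive Theorem \ref{main} from an inequality for the counting function of the spectrum (Theorem \ref{key}). That inequality also describes what follows a large gap: if $\lambda_{k+1}>2\lambda_k$, then at least $ck^2$ eigenvalues lie in $[0,3\lambda_k]$, where $c>0$ is universal. The order $k^2$ is attained by spheres.

\subsection{Failure of the one-dimensional bound}
Ashbaugh and Benguria \cite{AB} proved the sharp inequality
\begin{align}\label{ab}
\lambda_j\leq\lceil j/k\rceil^2\lambda_k
\end{align}
for Dirichlet eigenvalues of Schr\"odinger operators with nonnegative potential on an interval. Differentiating eigenfunctions, one sees that \eqref{ab} also holds for the nonzero Neumann eigenvalues of an interval with a log-concave weight. It is therefore a natural candidate for an exact dimension-free bound under $\ric_\mu\geq0$. We show that it is false, even without a weight.

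\begin{thm}\label{counter}
There is a smooth Riemannian metric of positive Ricci curvature on $S^3$ whose Laplacian satisfies $\lambda_4>4\lambda_2$.
\end{thm}

In particular, the sequence $\sqrt{\lambda_k}$ need not be subadditive.

\subsection{Organization of the paper}
Section 2 contains the facts we need about the heat semigroup and needle decompositions. Theorem \ref{main} is proved in Section 3 and Theorem \ref{counter} in Section 4. Section 5 lists the questions that our results leave open.

\section{Preliminaries}

In Sections 2 and 3, $(M,\mu)$ is a closed weighted Riemannian manifold with $\ric_\mu\geq0$. We may assume $\dim M\geq2$, because taking the product with a short circle leaves a given bounded part of the spectrum unchanged.

We write $A\lesssim B$ if $A\leq CB$ for a universal constant $C$. Integrals over $M$ are taken with respect to $\mu$. We denote the norm of $L^2(\mu)$ by $\|\cdot\|$ and put $\|w\|_{H^1}^2:=\|w\|^2+\|\nabla w\|^2$. The metric $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex vectors. We fix a real orthonormal basis $e_0=1,e_1,e_2,\dots$ with $\lap e_j=\lambda_je_j$, and set
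\[
N(\lambda):=\#\{j\geq0\mid\lambda_j\leq\lambda\}.
\]
Eigenfunctions, and solutions of the heat equation at positive times, belong to $W^{3,p}$ for every $p<\infty$. This regularity suffices for the computations below.

\subsection{The heat semigroup}
Let $P_t:=e^{-t\lap}$. We use three standard consequences of Bochner's formula (see \cite{BGL,BL}). For real $w\in C^1(M)$ and $t>0$,
\begin{align}\label{grad}
|\nabla P_tw|\leq P_t|\nabla w|,\qquad 2t|\nabla P_tw|^2\leq P_t(w^2).
\end{align}
For a positive solution $U_t$ of the heat equation,
\begin{align}\label{fisher}
\frac d{dt}\int U_t|\nabla\log U_t|^2\leq-2\int U_t|\hess\log U_t|^2.
\end{align}

\begin{lem}\label{heat}
Let $g\in C^2(M)$ be real, with $\|g\|=1$ and $\|\nabla g\|\leq1$. For $t>0$ put
\[
U_t:=P_t(g^2),\quad r_t:=\sqrt{U_t},\quad q_t:=\frac{|\nabla r_t|}{r_t},\quad\theta_t:=\frac{\lap U_t}{U_t}.
\]
Then $\|r_t\|=1$ and $\|\nabla r_t\|\leq\|\nabla g\|$. For every $T>0$ there is $t\in[T,2T]$ such that
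\[
\|r_t\nabla q_t\|+\|r_t\theta_t\|\lesssim T^{-1/2}.
\]
\end{lem}

\begin{proof}
The semigroup preserves integrals, so $\|r_t\|=1$. By \eqref{grad} and the Cauchy-Schwarz inequality, $|\nabla U_t|\leq2r_t(P_t|\nabla g|^2)^{1/2}$. This gives $\|\nabla r_t\|\leq\|\nabla g\|$.

In particular $\int U_t|\nabla\log U_t|^2\leq4$. By \eqref{fisher} there is $t\in[T,2T]$ with $\int U_t|\hess\log U_t|^2\leq2/T$. The function $q_t$ is Lipschitz and $|\nabla q_t|\leq\frac12|\hess\log U_t|$ a.e., so $\|r_t\nabla q_t\|^2\leq1/(2T)$.

Finally, for smooth real $w$ the second inequality in \eqref{grad} gives
\[
\Big|\int w\theta_tU_t\Big|=\Big|\int\langle\nabla P_tw,\nabla(g^2)\rangle\Big|
\leq2\|g\nabla P_tw\|\leq\sqrt{2/t}\,\|r_tw\|.
\]
Hence $\|r_t\theta_t\|^2\leq2/T$.
\end{proof}

\subsection{Needle decompositions}

\begin{thm}[{Klartag, \cite[Theorems 1.4 and 1.5]{Kl}}]\label{needle}
Let $u\in L^1(\mu)$ be real with $\int u=0$. There are a $1$-Lipschitz function $\varphi$ and a measurable set $Z$, on which $u=0$ a.e., with the following property. Up to a null set, $M\setminus Z$ is partitioned into unit speed minimizing geodesics $\gamma_\alpha:J_\alpha\to M$ with $\varphi(\gamma_\alpha(s))=s$, and
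\[
\mu|_{M\setminus Z}=\int(\gamma_\alpha)_*(p_\alpha(s)ds)\,d\nu(\alpha)
\]
for a measure $\nu$ of total mass at most $1$. For $\nu$-a.e.\ $\alpha$, $p_\alpha$ is a log-concave probability density on the interval $J_\alpha$, and $\int(u\circ\gamma_\alpha)p_\alpha\,ds=0$.
\end{thm}

The geodesics $\gamma_\alpha$ are called \emph{needles}. Note that $\nabla\varphi=\dot\gamma_\alpha$ a.e.\ on $M\setminus Z$.

\begin{rem}
The weight is smooth in \cite{Kl}. For $\psi\in C^2$, take smooth $\psi_j\to\psi$ in $C^2$. The function $\varphi$ and the needles depend only on the signed measure $u\,d\mu$, which we keep fixed. The needle densities for $\psi_j$ have $(\log p)''\leq o(1)$. By uniqueness of disintegration they are proportional to $e^{\psi-\psi_j}p_\alpha$. Letting $j\to\infty$ shows that $p_\alpha$ is log-concave.
\end{rem}

On each needle we shall use the following elementary estimates.

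\begin{lem}\label{oned}
Let $p$ be a log-concave probability density on a bounded interval $J$, and let $D:=\sup p$. Denote the norm of $L^2(p\,ds)$ by $|\cdot|_p$. For complex Lipschitz functions $w,z$ on $J$, with $w_J:=\int wp\,ds$, we have
\begin{enumerate}
\item $D|w-w_J|_p\leq2|w'|_p$;
\item $|w(s)|^2p(s)\leq D|w|_p^2+4|w|_p|w'|_p$ for all $s\in J$;
\item for $0<\eta\leq1$,
\[
\Big|\int wz'p\,ds\Big|\lesssim\big(\eta|w|_p+\eta^{-2}|w'|_p+|w_J|\big)\big(|z|_p+|z'|_p\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $J$ is closed and that $p$ is continuous on $J$. Extend $p$ by zero, and choose $s_0$ with $p(s_0)=D$. For $s\leq s_0$ and $t\geq0$, log-concavity gives $Dp(s-t)\leq p(s)p(s_0-t)$. Integrating in $t$ we get $D\int_{-\infty}^sp\leq p(s)$. Likewise $D\int_s^\infty p\leq p(s)$ for $s\geq s_0$. By Fubini's theorem,
\[
D\int|h-h(s_0)|p\,ds\leq\int|h'|p\,ds
\]
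for every Lipschitz $h$. The choice $h=|w-w(s_0)|^2$ proves (1). The choice $h=|w|^2$ gives
\begin{align}\label{mode}
D|w(s_0)|^2\leq D|w|_p^2+2|w|_p|w'|_p.
\end{align}
Since $p\geq p(s)$ between $s$ and $s_0$, we have $|w(s)|^2p(s)\leq D|w(s_0)|^2+2|w|_p|w'|_p$. Together with \eqref{mode} this proves (2).

If $D\geq\eta^2$, then (3) follows from (1) and the Cauchy-Schwarz inequality. Suppose that $D<\eta^2$. Let $dp$ be the distributional derivative of $p$ on $\R$. As $p$ increases up to $s_0$ and decreases afterwards, integration by parts and \eqref{mode} give
\[
\int|w|^2|dp|\leq2D|w(s_0)|^2+2|w|_p|w'|_p\leq2D|w|_p^2+6|w|_p|w'|_p.
\]
The same bound holds for $z$. Thus $\int|w|^2|dp|\lesssim(\eta|w|_p+\eta^{-1}|w'|_p)^2$ and $\int|z|^2|dp|\lesssim(|z|_p+|z'|_p)^2$. Now (3) follows from
\[
\int wz'p\,ds=-\int w'zp\,ds-\int wz\,dp
\]
and the Cauchy-Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}

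The main step is the following theorem.

\begin{thm}\label{key}
For all $\lambda>0$ and $0<\e\leq1$,
\[
\e^2N(\lambda)^2\lesssim\big(1+N(2\lambda)-N(\lambda)\big)\,N\big((2+\e)\lambda\big).
\]
\end{thm}

We first explain the idea. The products $e_ie_j$ with $\lambda_i,\lambda_j\leq\lambda$, suitably normalized, have Rayleigh quotient at most $2\lambda$ on average. Products of eigenfunctions are classical test functions on homogeneous spaces \cite{Li}, and powers of one eigenfunction are used in \cite{BH,TZ}. Our task is to show that the products cannot keep much of their mass in a space of small dimension. This follows from an $L^4$ bound for linear combinations of the $e_i$.

If such a bound failed, the square of an extremal function would be highly concentrated and would have Rayleigh quotient at most $4\lambda/3$. Under the curvature assumption, the heat flow turns such a function into approximate eigenfunctions with eigenvalue $3\lambda/2$. So concentration can occur only where the eigenfunctions with eigenvalues in $(\lambda,2\lambda]$ are large, and we measure this by a weight.

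\subsection{A weight associated with the spectrum}
In the proof of Theorem \ref{key} we rescale the metric so that $\lambda=2/3$. Put
\[
I:=\{0\}\cup\{j\mid2/3<\lambda_j\leq4/3\},\qquad m:=\#I=1+N(2\lambda)-N(\lambda),
\]
and define $a\in C^2(M)$ by
\[
(\lap+\tfrac16)a=a_0,\qquad a_0:=\Big(\sum_{j\in I}(\lambda_j+\tfrac16)^2e_j^2\Big)^{1/2}.
\]

\begin{lem}\label{weight}
We have
\[
a\geq\Big(\sum_{j\in I}e_j^2\Big)^{1/2}\geq1,\qquad\lap a\geq-\frac a6,\qquad\|a\|^2\leq81m.
\]
If $r\in C^1(M)$ is real with $\|r\|\leq1$ and $\|\nabla r\|\leq1$, then $\|r\nabla\log a\|\leq3$.
\end{lem}

\begin{proof}
For a real unit vector $(c_j)_{j\in I}$ we have $(\lap+\frac16)\sum c_je_j\leq a_0$. The maximum principle gives $\sum c_je_j\leq a$, which proves the first assertion. The second holds because $a_0\geq0$, and the third because $\|a\|\leq6\|a_0\|\leq9\sqrt m$.

Multiply $\lap a\geq-a/6$ by $r^2/a$ and integrate by parts. For $X:=\|r\nabla\log a\|$ we obtain $X^2\leq2X+1/6$, so $X\leq3$.
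\end{proof}

For a complex Lipschitz function $f$ we put
\begin{align*}
[f]&:=\inf_{B}\Big(\|f1_B\|+\int_{M\setminus B}|f|a\Big),\\
\res(f)&:=\sup_{w}\Big|\int\big(\langle\nabla f,\nabla w\rangle-fw\big)\Big|.
\end{align*}
Here $B$ ranges over Borel sets, and $w$ over smooth complex functions with $\|w\|_{H^1}\leq1$. The quantity $[f]$ is monotone in $|f|$, and $\int|f|\leq[f]$. The quantity $\res(f)$ measures how far $f$ is from solving $\lap f=f$.

\begin{lem}\label{resid}
We have $\|f\|\leq5\res(f)+[f]$.
\end{lem}

\begin{proof}
Write $f=\sum c_je_j$, and let $\Pi$ be the orthogonal projection onto the span of $\{e_j\}_{j\in I}$. Then
\[
\res(f)^2=\sum_j\frac{(\lambda_j-1)^2}{\lambda_j+1}|c_j|^2\geq\frac1{21}\|f-\Pi f\|^2.
\]
By Lemma \ref{weight}, $\|\Pi h\|=|(\int he_j)_{j\in I}|\leq\int|h|a$ for every $h\in L^2(\mu)$. Splitting $f=f1_B+f1_{M\setminus B}$, we get $\|\Pi f\|\leq[f]$.
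\end{proof}

\subsection{A weighted Nash inequality}
We apply Lemma \ref{resid} to two kinds of approximate eigenfunctions. The first kind handles functions of very small energy. Similar functions, with a distance function as the phase, are used in the study of the essential spectrum of open manifolds; see \cite{CL}.

\begin{lem}\label{low}
There is a universal constant $C_0\geq1$ such that
\[
\|G\|\leq C_0\big(\|\nabla G\|+[G]\big)
\]
for every Lipschitz function $G\geq0$.
\end{lem}

\begin{proof}
Put $\bar G:=\int G$, apply Theorem \ref{needle} to $G-\bar G$, and let $f:=Ge^{i\varphi}$. Given a smooth $w$ with $\|w\|_{H^1}\leq1$, put $z:=e^{i\varphi}w$. Then $\|z\|_{H^1}\leq2$, and
\begin{align*}
\int\big(\langle\nabla f,\nabla w\rangle-fw\big)
={}&\int e^{i\varphi}\langle\nabla G,\nabla w\rangle+i\int G\langle\nabla\varphi,\nabla z\rangle\\
&-\int(1-|\nabla\varphi|^2)Gz.
\end{align*}
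The first integral on the right has modulus at most $\|\nabla G\|$. On $Z$ we have $G=\bar G$ a.e., so the contribution of $Z$ to the other two integrals is $\lesssim\bar G$ in modulus.

On $M\setminus Z$ the last integrand vanishes, and $\langle\nabla\varphi,\nabla z\rangle$ is the derivative of $z$ along the needle. The mean of $G$ on almost every needle is $\bar G$. We apply Lemma \ref{oned} (3) on each needle and integrate in $\alpha$ using the Cauchy-Schwarz inequality. Altogether,
\[
\res(f)\lesssim\eta\|G\|+\eta^{-2}\|\nabla G\|+\bar G\qquad(0<\eta\leq1).
\]
Since $|f|=G$ and $\bar G\leq[G]$, the assertion follows from Lemma \ref{resid} when $\eta$ is a sufficiently small universal constant.
\end{proof}

The second kind consists of complex powers of a solution of the heat equation. They lead to the next proposition. For Nash inequalities with weights of this type in a different context, see \cite{BBGM}.

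\begin{prop}\label{nash}
If $g\in C^2(M)$ is real and $\|\nabla g\|^2\leq\frac{17}{18}\|g\|^2$, then
\[
\|g\|\lesssim\int|g|a.
\]
\end{prop}

\begin{proof}
Assume that $\|g\|=1$. Let $T\geq1$, choose $t\in[T,2T]$ by Lemma \ref{heat}, and write $U,r,q,\theta$ for $U_t,r_t,q_t,\theta_t$.

\begin{claim}\label{claim}
We have $\|r1_{\{q\leq1\}}\|\lesssim T^{-1/2}+[r]$.
\end{claim}

\begin{proof}
Put $h_0:=1/(2C_0)$ and $G:=r(1-q/h_0)_+$. Then $|\nabla G|\leq h_0G+r|\nabla q|/h_0$ a.e. Lemmas \ref{low} and \ref{heat} give $\|G\|\lesssim T^{-1/2}+[r]$. Therefore
\begin{align}\label{smallq}
\|r1_{\{q\leq h_0/2\}}\|\lesssim T^{-1/2}+[r].
\end{align}

Next let $h_0/2\leq h\leq1$. Since $h\leq1$, there is $\beta\in\mathbb C$ with $\operatorname{Re}\beta=1/2$ and $|\beta|=1/(2h)$. Using $\beta(1-\beta)=|\beta|^2$ and $|\nabla\log U|=2q$, we find
\[
|U^\beta|=r,\qquad|\nabla U^\beta|=\frac qh\,r,\qquad\lap U^\beta=\Big(\beta\theta+\frac{q^2}{h^2}\Big)U^\beta.
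\]
Put $\chi:=(1-30|q/h-1|)_+$ and $f:=\chi U^\beta$. Integration by parts gives
\begin{align*}
\int\big(\langle\nabla f,\nabla w\rangle-fw\big)
={}&\int U^\beta\langle\nabla\chi,\nabla w\rangle-\int w\langle\nabla\chi,\nabla U^\beta\rangle\\
&+\int\Big(\beta\theta+\frac{q^2}{h^2}-1\Big)fw.
\end{align*}
On the support of $\chi$ we have $|q^2/h^2-1|\leq1/10$. Also $|\nabla\chi|\leq30|\nabla q|/h$ and $1/h\lesssim1$. Hence Lemma \ref{heat} yields
\[
\res(f)\leq\tfrac1{10}\|f\|+CT^{-1/2}
\]
with a universal $C$. By Lemma \ref{resid}, $\|f\|\lesssim T^{-1/2}+[r]$, and so
\begin{align}\label{midq}
\|r1_{\{|q-h|\leq h/60\}}\|\lesssim T^{-1/2}+[r].
\end{align}
A universal number of the intervals $[59h/60,61h/60]$ covers $[h_0/2,1]$. The claim follows from \eqref{smallq} and \eqref{midq}.
\end{proof}

Since $\int q^2r^2=\|\nabla r\|^2\leq17/18$, we have $\|r1_{\{q\leq1\}}\|^2\geq1/18$. We now fix $T$ to be a large universal constant. Claim \ref{claim} then gives $[r]\geq c_1$ for a universal $c_1\in(0,1]$.

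Put $L:=2/c_1$ and $B:=\{r\leq La\}$. Then $\int_{M\setminus B}ra\leq1/L=c_1/2$, and hence
\begin{align}\label{bulk}
\int_BU\geq c_1^2/4.
\end{align}

It remains to carry \eqref{bulk} back to time $0$. For $0<\kappa\leq1/2$ put
\[
\Theta(y):=(1+y)^{1-\kappa}-1,\qquad y_s:=\frac{U_s}{a^2},\qquad E(s):=\int a^2\Theta(y_s),
\]
where $U_0=g^2$. The function $E$ is continuous on $[0,t]$. For $0\leq y\leq L^2$ we have $\Theta(y)\geq\sqrt{1+y}-1\geq y/(2+L)$. Thus \eqref{bulk} gives
\[
E(t)\geq c_2:=\frac{c_1^2}{4(2+L)},
\]
and $c_2$ does not depend on $\kappa$. Since $|y\Theta''(y)|\leq\kappa$, Lemmas \ref{heat} and \ref{weight} show that for $s>0$,
\[
E'(s)=-4\int y_s\Theta''(y_s)\langle\nabla r_s-r_s\nabla\log a,\nabla r_s\rangle\leq16\kappa.
\]
Choose $\kappa:=c_2/(64T)$, so that $E(0)\geq c_2/2$. By $\Theta(y)\leq y^{1-\kappa}$ and H\"older's inequality,
\[
\frac{c_2}2\leq\int a^{2\kappa}|g|^{2-2\kappa}\leq\Big(\int|g|a\Big)^{2\kappa}\Big(\int g^2\Big)^{1-2\kappa}=\Big(\int|g|a\Big)^{2\kappa}.
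\]
As $c_2$ and $\kappa$ are universal, the proposition is proved.
\end{proof}

\subsection{Products of eigenfunctions}
Let $n:=N(\lambda)$, and let $V$ be the real span of $e_0,\dots,e_{n-1}$.

\begin{prop}\label{four}
Every $f\in V$ satisfies $\int f^4a^{-2}\lesssim\|f\|^4$.
\end{prop}

\begin{proof}
Let $f$ maximize $\int f^4a^{-2}$ on the unit sphere of $V$, and denote the maximum by $b$. Then $\int f^3a^{-2}w=b\int fw$ for all $w\in V$. Taking $w=\lap f$, we get
\begin{align}\label{el}
\int\langle\nabla f,\nabla(f^3a^{-2})\rangle=b\|\nabla f\|^2\leq\tfrac23b.
\end{align}
For $y_1,y_2\in C^1(M)$, integration by parts gives
\begin{align}\label{ground}
\int\langle\nabla(ay_1),\nabla(ay_2)\rangle=\int a^2\langle\nabla y_1,\nabla y_2\rangle+\int y_1y_2\,a\lap a.
\end{align}
Put $y:=f/a$ and $g:=ay^2$, and let
\[
X:=\int a^2y^2|\nabla y|^2,\qquad Y:=\int y^4a\lap a.
\]
We have $\|g\|^2=b$, and $Y\geq-b/6$ by Lemma \ref{weight}. By \eqref{ground}, the inequality \eqref{el} reads $3X+Y\leq\frac23b$. Using \eqref{ground} again,
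\[
\|\nabla g\|^2=4X+Y=\tfrac43(3X+Y)-\tfrac13Y\leq\big(\tfrac89+\tfrac1{18}\big)b=\tfrac{17}{18}\|g\|^2.
\]
Proposition \ref{nash} now gives $\sqrt b\lesssim\int ga=\int f^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
In this proof the indices $i,j$ run from $0$ to $n-1$. Put
\[
K(x,y):=\sum_ie_i(x)e_i(y),\qquad\rho(x):=K(x,x)\geq1,\qquad S_{ij}:=\frac{e_ie_j}{\sqrt\rho}.
\]
Write $(e_i)_i=\sqrt\rho\,v$ with $|v|=1$. Then $(S_{ij})=\sqrt\rho\,v\otimes v$, so $\sum S_{ij}^2=\rho$ and
\[
\sum_{i,j}|\nabla S_{ij}|^2=|\nabla\sqrt\rho|^2+2\rho|\nabla v|^2\leq2\sum_i|\nabla e_i|^2.
\]
Thus $\sum\|S_{ij}\|^2=n$ and $\sum\|\nabla S_{ij}\|^2\leq2\lambda n$.

Let $\Pi$ be the spectral projection of $\lap$ for the interval $[0,(2+\e)\lambda]$. Then $(2+\e)\sum\|S_{ij}-\Pi S_{ij}\|^2\leq2n$, whence
\begin{align}\label{lower}
\sum_{i,j}\|\Pi S_{ij}\|^2\geq\frac{\e n}3.
\end{align}
The left-hand side is the inner product in $L^2(\mu\times\mu)$ of the integral kernel of $\Pi$ with
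\[
Q(x,y):=\sum_{i,j}S_{ij}(x)S_{ij}(y)=\frac{K(x,y)^2}{\sqrt{\rho(x)\rho(y)}}.
\]
The kernel of $\Pi$ has squared norm $N((2+\e)\lambda)$. So \eqref{lower} implies
\begin{align}\label{cs}
\frac{\e^2n^2}9\leq N((2+\e)\lambda)\iint Q^2.
\end{align}

To bound the last integral we use
\[
\frac2{\rho(x)\rho(y)}\leq\frac{a(x)^2}{\rho(x)^2a(y)^2}+\frac{a(y)^2}{\rho(y)^2a(x)^2}.
\]
The function $K(x,\cdot)$ belongs to $V$ and has squared norm $\rho(x)$. By symmetry, Proposition \ref{four} and Lemma \ref{weight},
\[
\iint Q^2\leq\int\frac{a(x)^2}{\rho(x)^2}\Big(\int\frac{K(x,y)^4}{a(y)^2}\,d\mu(y)\Big)d\mu(x)\lesssim\|a\|^2\lesssim m.
\]
Substituting this into \eqref{cs} completes the proof.
\end{proof}

\subsection{Completion of the proof}
Theorem \ref{key} gives Theorem \ref{main} when $m/k$ is small. In the remaining range a bound with an unspecified constant is enough. We obtain it by averaging over frequencies, as Kr\"oger \cite{Kr} did for Euclidean domains, with $\varphi$ in place of a linear function.

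\begin{lem}\label{far}
For $j\geq k\geq1$ we have $\lambda_j\lesssim(j/k)^2\lambda_k$.
\end{lem}

\begin{proof}
Rescale so that $\lambda_k=1$. Sums over $l$ run from $1$ to $k$. Put $\sigma:=\sum e_l^2$. The average of $(\sum\pm e_l)^4$ over all choices of signs is at most $3\sigma^2$. Hence some $u=\sum\pm e_l$ satisfies $\int_{\{\sigma>0\}}u^4/\sigma\leq3k$. Note that $\|\nabla u\|^2\leq\|u\|^2=k$.

Apply Theorem \ref{needle} to $u$. Let $\mathcal A$ be the set of $\alpha$ with $\sup p_\alpha\leq4$, and let $A$ be the union of the corresponding needles. By Lemma \ref{oned} (1), $\int_{M\setminus A}u^2\leq k/4$. The Cauchy-Schwarz inequality gives $(3k/4)^2\leq3k\int_A\sigma$, that is,
\begin{align}\label{wide}
\int_A\sigma\geq\frac{3k}{16}.
\end{align}

Let $R\geq1$, and let $\Pi$ be the spectral projection for $[0,512R^2]$. Put $f_{l,\xi}:=e^{i\xi\varphi}e_l$. For $|\xi|\leq R$ we have $\|\nabla f_{l,\xi}\|^2\leq2R^2$, so $\|f_{l,\xi}-\Pi f_{l,\xi}\|\leq1/16$. Taking the inner product of $1_Af_{l,\xi}$ with $f_{l,\xi}$, we get $\int_Ae_l^2\leq\|\Pi(1_Af_{l,\xi})\|+1/16$. By \eqref{wide} and the Cauchy-Schwarz inequality,
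\begin{align}\label{proj}
\sum_l\|\Pi(1_Af_{l,\xi})\|^2\geq\frac k{64}\qquad(|\xi|\leq R).
\end{align}

Now let $g$ be any one of the eigenfunctions $e_0,e_1,\dots$. For $f$ in the real span of $e_1,\dots,e_k$, put
\[
b_s(f):=\int_{\mathcal A}(fg)(\gamma_\alpha(s))\,p_\alpha(s)\,d\nu(\alpha),
\]
where the integrand is zero if $s\notin J_\alpha$. If $\|f\|=1$, then Lemma \ref{oned} (2) gives $\int_{\mathcal A}f(\gamma_\alpha(s))^2p_\alpha(s)d\nu\leq8$. Consequently
\[
\sum_lb_s(e_l)^2=\sup_{\|f\|=1}b_s(f)^2\leq8\int_{\mathcal A}g(\gamma_\alpha(s))^2p_\alpha(s)\,d\nu(\alpha).
\]
Since $\int_Af_{l,\xi}\,g=\int_\R e^{i\xi s}b_s(e_l)ds$, Plancherel's theorem yields
\[
\int_\R\sum_l\Big|\int_Af_{l,\xi}\,g\Big|^2d\xi\leq16\pi.
\]
Sum this over the eigenfunctions $g$ in the range of $\Pi$ and compare with \eqref{proj}. We obtain $Rk/32\leq16\pi N(512R^2)$. For $R:=512\pi(j+1)/k$ this says $N(512R^2)\geq j+1$, so $\lambda_j\leq512R^2$.
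\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k,m\geq1$ be as in the theorem. Suppose that $m\leq k$, $0<\e\leq1$ and $\lambda_{k+m}>(2+\e)\lambda_k$. Then
\[
k+1\leq N(\lambda_k)\leq N(2\lambda_k)\leq N((2+\e)\lambda_k)\leq k+m.
\]
Theorem \ref{key} gives $\e^2k^2\lesssim m(k+m)\leq2mk$. Thus $\e<C_1\sqrt{m/k}$ for a universal constant $C_1\geq1$. It follows that
\[
\lambda_{k+m}\leq\big(2+C_1\sqrt{m/k}\big)\lambda_k\qquad\text{whenever }m/k\leq C_1^{-2}.
\]
If $m/k>C_1^{-2}$, then Lemma \ref{far} gives $\lambda_{k+m}\lesssim(1+m/k)^2\lambda_k\lesssim(m/k)^2\lambda_k$. This proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{counter}}

The Neumann eigenvalues of a flat equilateral triangle satisfy $\lambda_4=4\lambda_2$. We increase the ratio by making the triangle slightly hyperbolic, and we compensate for the negative curvature by a weight. We then approximate the weighted triangle by collapsing $3$-spheres.

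Consider the plane $\{x\in\R^3\mid x_1+x_2+x_3=0\}$, with indices read modulo $3$. Put $s_j:=x_j-x_{j+1}+2\pi/3$. Then
\[
T:=\{s_1,s_2,s_3\geq0\}
\]
is an equilateral triangle centered at $0$.

For small $\delta>0$, let $X_\delta$ be the Klein model of the hyperbolic plane of curvature $-\delta$ on the disc $\{\delta|x|^2<1\}$. Its area element is $dA_\delta=(1-\delta|x|^2)^{-3/2}dx$, and
\[
|df|_\delta^2=(1-\delta|x|^2)\big(|\nabla f|^2-\delta|\langle x,\nabla f\rangle|^2\big),
\]
where the right-hand side is Euclidean. The set $T$ is a geodesic triangle in $X_\delta$. Put
\[
G(x):=\tfrac32\,\delta\,d_{X_\delta}(0,x)^2.
\]
By Hessian comparison, $\hess G\geq3\delta$ on $X_\delta$. Let $T_\delta$ be the triangle $T\subseteq X_\delta$ with the probability measure proportional to $\sqrt{1-G}\,dA_\delta$.

\begin{lem}\label{triangle}
The weighted Neumann eigenvalues of $T_\delta$ satisfy
\[
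\frac{\lambda_4(T_\delta)}{\lambda_2(T_\delta)}=4+\frac32\delta+o(\delta)\qquad(\delta\to0).
\]
\end{lem}

\begin{proof}
Up to a factor $1+O(\delta^2)$, uniform in $f$, the Rayleigh quotient of $T_\delta$ is
\begin{align}\label{rayleigh}
\frac{\int_T\big\{|\nabla f|^2-\delta\big(\frac14|x|^2|\nabla f|^2+|\langle x,\nabla f\rangle|^2\big)\big\}dx}{\int_T(1+\frac34\delta|x|^2)|f|^2dx}.
\end{align}
By Lam\'e's formula (see \cite{Mc}), the Neumann eigenvalues of the flat triangle $T$ are $\frac23(i^2+ij+j^2)$, one for each ordered pair of integers $i,j\geq0$. Thus
\[
\lambda_1=\lambda_2=\tfrac23,\qquad\lambda_3=2,\qquad\lambda_4=\lambda_5=\tfrac83<\lambda_6.
\]
For $n=1,2$, the complex eigenspace of $2n^2/3$ is spanned by
\[
u_n:=\sum_{j=1}^3\exp\big(in(x_j-2\pi j/3)\big)
\]
and $\bar u_n$. The cyclic permutation of the coordinates preserves both integrals in \eqref{rayleigh}, and it multiplies $u_n$ and $\bar u_n$ by different cube roots of unity. Hence the first order perturbation is a scalar on this eigenspace. By perturbation theory, both eigenvalues have the same derivative at $\delta=0$ as the quotient \eqref{rayleigh} with $f=u_n$.

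Put $C_n:=\sum_j\cos ns_j$ and $D_n:=\sum_jx_jx_{j+1}\cos ns_j$. In the plane we have $|\nabla x_j|^2=2/3$ and $\langle\nabla x_j,\nabla x_{j+1}\rangle=-1/3$. Therefore
\begin{gather*}
|u_n|^2=3+2C_n,\qquad|\nabla u_n|^2=n^2\big(2-\tfrac23C_n\big),\\
|\langle x,\nabla u_n\rangle|^2=n^2\big(|x|^2+2D_n\big).
\end{gather*}

Denote by $\av$ the Euclidean average over $T$. The variable $z:=1-s_1/(2\pi)$ has density $2z$ on $[0,1]$. Given $z$, we have $x_1-x_2=2\pi(2/3-z)$, and $x_3$ is uniformly distributed on $[-2\pi z/3,2\pi z/3]$. The integrals of $z$, $z^2$, $z^3$ against $\cos2\pi nz$ over $[0,1]$ are $0$, $2/(2\pi n)^2$, $3/(2\pi n)^2$ respectively. It follows that $\av(\cos ns_1)=0$ and
\[
\av\big((x_1-x_2)^2\cos ns_1\big)=\frac2{3n^2},\qquad\av\big(x_3^2\cos ns_1\big)=\frac2{9n^2}.
\]
Now $|x|^2=\frac12(x_1-x_2)^2+\frac32x_3^2$ and $4x_1x_2=x_3^2-(x_1-x_2)^2$. By symmetry,
\[
\av(C_n)=0,\qquad\av(|x|^2C_n)=\frac2{n^2},\qquad\av(D_n)=-\frac1{3n^2}.
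\]
So the logarithmic derivative of \eqref{rayleigh} at $\delta=0$, for $f=u_n$, equals
\[
-\frac32\av(|x|^2)-\frac5{12}\av(|x|^2C_n)-\av(D_n)=-\frac32\av(|x|^2)-\frac1{2n^2}.
\]
The value for $n=2$ exceeds the value for $n=1$ by $3/8$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Fix $\delta>0$ so small that $G<1/2$ on $T$ and $\lambda_4(T_\delta)>4\lambda_2(T_\delta)$. Let $d_1,d_2,d_3$ be the distances in $X_\delta$ to the three half-planes whose intersection is $T$. These functions are convex. Take a smooth convex function $\zeta$ on $\R$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. For $l\geq1$ put
\[
G_l:=G+l\sum_j\zeta(d_j),\qquad\Omega_l:=\{G_l\leq1\}.
\]
Then $G_l$ is smooth, $\hess G_l\geq3\delta$, and $G_l=G$ on $T$. The compact convex sets $\Omega_l$ decrease to $T$.

Choose $\e=\e_l\in(0,1/l]$ with $\e|\nabla G_l|\leq1/l$ on $\Omega_l$. On $X_\delta\times\R^2$ put
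\[
\Phi(x,y):=G_l(x)+|y|^2/\e^2,\qquad\Sigma_l:=\{\Phi=1\}.
\]
The function $\Phi$ is proper, has positive definite Hessian, and has minimum $0$. Hence $\Sigma_l$ is diffeomorphic to $S^3$, and its shape operator $A$, which represents $\hess\Phi/|\nabla\Phi|$, is positive definite.

\begin{claim}
The induced metric on $\Sigma_l$ has positive Ricci curvature.
\end{claim}

\begin{proof}
At $(x,y)\in\Sigma_l$, take a unit vector $v\in\R^2$ orthogonal to $y$. It is a principal direction, with curvature $\kappa_0=2/(\e^2|\nabla\Phi|)$. Let $\kappa_1,\kappa_2>0$ be the other principal curvatures. The eigenvalues of $(\operatorname{tr}A)A-A^2$ are
\[
\kappa_0(\kappa_1+\kappa_2),\qquad\kappa_1(\kappa_0+\kappa_2),\qquad\kappa_2(\kappa_0+\kappa_1).
\]
Let $w\neq0$ be tangent to $\Sigma_l$. Denote by $w'$ its component orthogonal to $v$, and by $w_X$ its component along $X_\delta$. In the Gauss equation, the ambient curvature contributes at least $-\delta|w_X|^2$ to $\ric(w,w)$. Therefore
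\[
\ric(w,w)>-\delta|w_X|^2+\kappa_0\langle Aw',w'\rangle\geq\Big(\frac6{\e^2|\nabla\Phi|^2}-1\Big)\delta|w_X|^2.
\]
The right-hand side is nonnegative, since $\e^2|\nabla\Phi|^2=\e^2|\nabla G_l|^2+4(1-G_l)\leq5$.
\end{proof}

The projection $\Sigma_l\to\Omega_l$ is onto and $1$-Lipschitz. Its fibers are circles of radius $\e\sqrt{1-G_l}$. This radius is concave along geodesics of $\Omega_l$, so its total variation along such a geodesic is at most $2\e$. Lifting geodesics, we see that the projection changes distances by at most $(2+\pi)\e$. It pushes the volume of $\Sigma_l$ forward to
\[
2\pi\e\big(1-G_l+\tfrac14\e^2|\nabla G_l|^2\big)^{1/2}dA_\delta.
\]
Hence $\Sigma_l$, with normalized volume, converges to $T_\delta$ in the measured Gromov-Hausdorff sense.

By a theorem of Cheeger and Colding \cite[Section 7]{CC}, if closed manifolds of fixed dimension with a common lower Ricci bound converge in this sense to a compact space, then each eigenvalue converges to the corresponding eigenvalue of the limit. The Laplacian of the limit is defined by the Dirichlet energy of Lipschitz functions, so on $T_\delta$ it is the weighted Neumann Laplacian. Thus $\lambda_4(\Sigma_l)>4\lambda_2(\Sigma_l)$ for large $l$.
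\end{proof}

\section{Questions}

Corollary \ref{cor} gives the order of the error term for fixed $m$, but our proof does not give its best coefficient. The example \eqref{rp} suggests the following.

\begin{quest}
Is $\limsup_{k\to\infty}\sqrt k\,(\Lambda(k,1)-2)=2\sqrt2$?
\end{quest}

We do not know whether the factor $\sqrt m$ in Theorem \ref{main} is necessary.

\begin{quest}
Are there universal constants $c,C>0$ such that $\Lambda(k,m)\leq2+C/\sqrt k$ whenever $m\leq ck$?
\end{quest}

Circles show that such a constant $c$ cannot exceed $\sqrt2-1$. Finally, Theorem \ref{counter} disproves $\sqrt{\lambda_{k+l}}\leq\sqrt{\lambda_k}+\sqrt{\lambda_l}$ for $k=l=2$, but it says nothing about $l=1$.

\begin{quest}
Does $\ric_\mu\geq0$ imply $\sqrt{\lambda_{k+1}}\leq\sqrt{\lambda_k}+\sqrt{\lambda_1}$ for every $k$?
\end{quest}

\end{document}
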